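\documentclass[11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Q{\mathbb{Q}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\def\La{\Lambda}
\def\p{\varpi}
\def\G{\widetilde{G}}
\def\cS{\mathcal{S}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\cX{\mathcal{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}

\title[Covers of Anisotropic Groups]{Metaplectic Covers of Anisotropic Groups Over $p$-adic Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $D$ be a central division algebra of degree at least two over a $p$-adic field $F$, other than the quaternion algebras over $\Q_2$ and $\Q_3$. We prove that $H^2(SL_1(D),\Q/\Z)$ is cyclic, of order the number of $p$-power roots of unity in $F$. This is a conjecture made by Prasad and Raghunathan in 1988. It follows that, outside these two cases, every finite cyclic cover of an absolutely almost simple, simply connected $p$-adic group has the same genuine representations as a Brylinski--Deligne cover, and so has a dual group.
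\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, let $\mu(F)$ be its group of roots of unity, and let $p^w$ be the order of the $p$-primary part of $\mu(F)$. Let $G$ be the group of $F$-points of an absolutely almost simple, simply connected group over $F$. This paper is concerned with the classification of the covering groups of $G$, that is, of the central extensions of topological groups
\[
1\rightarrow\mu_n\rightarrow\G\rightarrow G\rightarrow 1.
\]
The representations of $\G$ on which $\mu_n$ acts by a given faithful character depend only on the resulting class in $H^2(G,\Q/\Z)$, so the problem is to compute this cohomology group.

The Langlands programme for covering groups has been set up for one family of extensions, those built from a Weyl group invariant quadratic form and the Hilbert symbol. McNamara's Satake isomorphism and dual group \cite{mcn}, their geometric counterparts due to Finkelberg and Lysenko \cite{fl}, and Weissman's $L$-group \cite{weissman} are all expressed in terms of this form. One would like to know that there are no other covers. For isotropic groups this is the outcome of work of Moore \cite{moore}, Matsumoto \cite{matsumoto}, Deodhar \cite{deodhar}, Prasad and Raghunathan \cite{pr1}, Deligne \cite{deligne} and Prasad \cite{prasad}.

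The anisotropic groups are the norm one groups $SL_1(D)$ of central division algebras \cite{kneser}. Setting aside the quaternion algebra over $\Q_2$, Prasad and Raghunathan \cite{pr2} proved that $H^2(SL_1(D),\Q/\Z)$ is a cyclic $p$-group of order at least $p^w$, and conjectured that $p^w$ is the correct order. The best result known to us is that of Ershov and Weigel \cite{ew}. They give an upper bound when $p\geq 5$, and find the exact order when $F$ is cyclotomic, $p\geq 19$ and the degree of $D$ is not a power of $p$.

We prove in Theorem \ref{main} that
\[
H^2(SL_1(D),\Q/\Z)\cong\Z/p^w
\]
for every $p$, every $F$ and every $D$ other than the quaternion algebras over $\Q_2$ and $\Q_3$, and that the extension of Brylinski and Deligne \cite{bd} is a generator. The results of \cite{pr2} and \cite{ew} are not used.

The proof has two independent halves. Suppose first that $D$ has degree $d$ and invariant $1/d$. The isomorphism between the Lubin--Tate and Drinfeld towers identifies the quotient of projective space by $SL_1(D)$ with the quotient of Drinfeld's symmetric space by $SL_d(F)$. Computing $H^2$ of this quotient in both ways reduces the problem to the theorem of Moore and Matsumoto. The main input is the calculation of the mod $p$ cohomology of Drinfeld's space by Colmez, Dospinescu and Nizio\l\ \cite{cdn}. The idea of using the two towers to study the cohomology of $O_D^\times$ appears, with different coefficients, in the work of Barthel, Schlank, Stapleton and Weinstein \cite{bssw,bssw2}.

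An algebra of any other invariant acquires invariant $1/d$ over a suitable unramified extension. The second half of the proof is a descent theorem for $H^2$ along such extensions, Theorem \ref{descent}. We regard the finite quotients of $SL_1(D)$ as the rational points of perfect algebraic groups over the residue field, and show that their second cohomology is computed by algebraic cochains modulo Frobenius. Comparisons of this kind by means of torus weights go back to Cline, Parshall, Scott and van der Kallen \cite{cpsk}, and the use of a bar construction to pass to Frobenius fixed points goes back to Quillen \cite{quillen}. Here we need a comparison that is valid over every finite field, however small.

We finish with the consequence for dual groups, and with a comment on the two excluded algebras.

\section{Preliminaries}\label{prelim}

Let $O_F$ be the valuation ring of $F$, let $\p$ be a uniformiser and let $q=p^f$ be the order of the residue field. We write $F_m$ for the unramified extension of $F$ of degree $m$. The cohomology of a topological group is always computed with continuous cochains, and $\Q/\Z$ has the discrete topology.

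Let $D$ be a central division algebra over $F$ of degree $d\geq 2$, with maximal order $O_D$ and reduced norm $\Nrd$. We fix an unramified maximal subfield $L$ of $D$, and a uniformiser $\Pi$ with $\Pi^d=\p$ which normalises $L$. Conjugation by $\Pi$ induces a generator $\gamma$ of $\Gal(L/F)$.

Put $S=SL_1(D)$ and $S_i=S\cap(1+\Pi^iO_D)$ for $i\geq 1$. The quotient $S/S_1$ is the group of norm one elements of $\F_{q^d}$, which is cyclic of order $(q^d-1)/(q-1)$. Taking the leading coefficient identifies $S_i/S_{i+1}$ with $\F_{q^d}$ if $d\nmid i$, and with the kernel of the trace to $\F_q$ if $d\mid i$. These facts may be found in \cite{riehm}.

\begin{lemma}\label{perfect}
We have $H^1(S,\Q_p/\Z_p)=0$. The group $H^2(S,\Q/\Z)$ is $p$-primary, and its $p^h$-torsion subgroup is $H^2(S,\Z/p^h)$.
\end{lemma}

\begin{proof}
We claim that $S_i\subset[S,S]S_{i+1}$ for all $i\geq 1$. If $d\nmid i$, then $t\in S/S_1$ acts on $S_i/S_{i+1}$ as multiplication by $t/\gamma^i(t)$. This scalar is not always $1$, since $S/S_1$ is too large to lie in a proper subfield of $\F_{q^d}$. If $d\mid i$, take elements of $S_1$ and $S_{i-1}$ with leading coefficients $x$ and $y$. Their commutator has image $z-\gamma^{-1}(z)$ in $S_i/S_{i+1}$, where $z=x\gamma(y)$, and every element of trace zero has this form. This proves the claim, and with it the first assertion.

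For a prime $\ell\neq p$ we have $H^2(S,\Q_\ell/\Z_\ell)=H^2(S/S_1,\Q_\ell/\Z_\ell)$, which vanishes because $S/S_1$ is cyclic. The last assertion follows from the first by the long exact sequence for multiplication by $p^h$.
\end{proof}

We say that a map of cochain complexes is \emph{$c$-connected} if its cone has no cohomology in degrees at most $c$. Equivalently, it is bijective on $H^i$ for $i\leq c$ and injective on $H^{c+1}$. A composite of $c$-connected maps is $c$-connected. If two complexes carry exhaustive increasing filtrations indexed by the non-negative integers, then a filtered map between them is $c$-connected as soon as the associated graded map is.

\section{The metaplectic extension}

Let ${\bf G}$ be an absolutely almost simple, simply connected group over $F$, and let $G={\bf G}(F)$. By \cite[Theorem 4.7]{bd}, the invariant quadratic form taking the value $1$ on short coroots determines a central extension of ${\bf G}$ by the Zariski sheaf ${\bf K}_2$. Taking $F$-points and pushing out by the Hilbert symbol $K_2(F)\rightarrow\mu(F)$ gives a topological central extension of $G$ by $\mu(F)$. We fix an embedding $\mu(F)\subset\Q/\Z$ and call the resulting element of $H^2(G,\Q/\Z)$ the \emph{metaplectic class}.

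For the split group we shall need the following classical result.

\begin{theorem}[Moore \cite{moore}, Matsumoto \cite{matsumoto}]\label{split}
For all $d\geq2$ and $h\geq 1$ we have $H^2(SL_d(F),\Z/p^h)\cong\Hom(\mu(F),\Z/p^h)$.
\end{theorem}

Our aim is its analogue for $S$.

\begin{theorem}\label{main}
Suppose that $D$ is not a quaternion algebra over $\Q_2$ or $\Q_3$. Then $H^2(SL_1(D),\Q/\Z)$ is cyclic of order $p^w$, and is generated by the metaplectic class.
\end{theorem}

The proof is completed in Section \ref{conclusion}. We deal first with the order of the metaplectic class, which recovers the lower bound of \cite{pr2}.

\begin{proposition}\label{lower}
The metaplectic class has order $p^w$ in $H^2(S,\Q/\Z)$.
\end{proposition}

\begin{proof}
By Lemma \ref{perfect} the order divides $p^w$, and it suffices to show, when $w\geq1$, that the pushout $\widetilde S$ of the extension to $\mu_p$ does not split. A splitting would be unique by the same lemma. The conjugation action of $D^\times$ lifts to the extension by ${\bf K}_2$ \cite[\S4]{bd}, and so would preserve this splitting.

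Let $y,x\in L^\times$ with $N_{L/F}(x)=1$. Then $y$ acts on the fibre over $x$ by an element $c(y,x)\in K_2(F)$. If $\widetilde S$ were split, then $c(y,x)$ would always have trivial image in $\mu_p$. We claim that, up to a sign depending on conventions,
\begin{equation}\label{comm}
c(y,x)=N_{L/F}\{y,x\}.
\end{equation}
Both sides are the values of sections of ${\bf K}_2$ over the $F$-torus $X$ that parametrises the pairs $(y,x)$, and both sections are trivial at the identity. After base change to $L$, where $y$ and $x$ become diagonal matrices, both are equal to $\prod_i\{y_i,x_i\}$; for the left hand side this is \cite[Proposition 4.13]{bd}. Sections of ${\bf K}_2$ over $X$ embed in $K_2(F(X))$, and by a theorem of Suslin (\cite{suslin}, see also \cite[\S2]{bd}) the map
\[
K_2(F(X))/K_2(F)\rightarrow K_2(L(X))/K_2(L)
\]
is injective. So the two sections differ by a constant, which must be trivial. This proves (\ref{comm}).

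The norm on $K_2$ corresponds to corestriction on Brauer groups, which preserves invariants. Hence the image of $c(y,x)$ in $\mu_p$ is the $p$-th Hilbert symbol $(y,x)$ of $L$, or its inverse. Take $x=\gamma(z)/z$ with $z=1+\p u$, where $u\in O_L$ has residue outside $\F_q$. Then $x$ is congruent to $1$ modulo $\p$ but not modulo $\p^2$, so it is not a $p$-th power in $L$. Thus $(y,x)\neq1$ for some $y$, and $\widetilde S$ does not split.
\end{proof}

\section{Measures on flag varieties}

In this section and the next, $G=SL_d(F)$. For a profinite set $X$ we write $\F_p[[X]]$ for the space of $\F_p$-valued measures on $X$. It is the dual of the space of locally constant functions, and we give it the profinite topology.

\begin{lemma}\label{measures}
Let $Q$ be a proper parabolic subgroup of $G$, and let $e$ be the dimension of $G/Q$ as a manifold over $\Q_p$. No non-zero element of $\F_p[[G/Q]]$ is fixed by an open subgroup of $G$. If $e\geq2$, then $H^1(G,\F_p[[G/Q]])=0$.
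\end{lemma}

\begin{proof}
By theorems of Lazard \cite{lazard} and Serre \cite{serre}, a torsion free analytic pro-$p$ group is a Poincar\'e duality group whose cohomological dimension is its dimension as a manifold. Let $K$ be any torsion free open pro-$p$ subgroup of $G$, and let $\delta=\dim K$. We first show that $H^i(K,\F_p[[G/Q]])=0$ for $i<e$.

The space $G/Q$ is a finite union of open orbits $K/K_0$ with $\dim K_0=\delta-e$. The module $\F_p[[K/K_0]]$ is the inverse limit of the modules $\F_p[K/K']$ over the open subgroups $K'\supset K_0$ of $K$. These have finite cohomology groups, so cohomology commutes with the limit. By Poincar\'e duality and Shapiro's lemma, $H^i(K,\F_p[[K/K_0]])$ is therefore dual to
\[
\varinjlim_{K'}H^{\delta-i}(K',\F_p)=H^{\delta-i}(K_0,\F_p),
\]
and this is zero for $i<e$. As $K$ may be taken arbitrarily small, the case $i=0$ gives the first assertion.

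If $e\geq 2$, the case $i=1$ shows that each class in $H^1(G,\F_p[[G/Q]])$ contains a cocycle $z$ that vanishes on $K$. Then $z(g)$ is fixed by $K\cap gKg^{-1}$, so is zero.
\end{proof}

Let $\cH$ be the set of hyperplanes in $F^d$, and let $\F_p[[\cH]]^0$ be the space of measures of total mass zero. We write $[H]$ for the Dirac measure at $H\in\cH$.

\begin{corollary}\label{steinberg}
Suppose that $(d-1)[F:\Q_p]\geq2$. Then $\F_p[[\cH]]^0$ has no non-zero $G$-invariants, and $H^1(G,\F_p[[\cH]]^0)$ is one dimensional, spanned by the cocycle $g\mapsto[gH]-[H]$.
\end{corollary}

\begin{proof}
Apply Lemma \ref{measures} to the long exact sequence associated to
$0\rightarrow\F_p[[\cH]]^0\rightarrow\F_p[[\cH]]\rightarrow\F_p\rightarrow0$.
\end{proof}

\section{The Lubin--Tate and Drinfeld towers}

We work over the completion $\C_p$ of an algebraic closure of $F$, and trivialise all Tate twists. Let $\Omega\subset\PP^{d-1}$ be Drinfeld's symmetric space, the complement of the $F$-rational hyperplanes. For each $H\in\cH$ choose an $F$-linear form $l_H$ with kernel $H$. We use the language of diamonds \cite{scholze}, and rely on two known theorems.

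The first combines results of Drinfeld \cite{drinfeld}, Gross and Hopkins \cite{gh}, Faltings \cite{faltings} and Fargues \cite{fargues}. For its formulation at infinite level see \cite{sw,berkeley}, and for the determinant map see \cite[\S2]{weinstein}.

\begin{theorem}\label{towers}
Let $D$ have invariant $1/d$. The Lubin--Tate space of infinite level $\cM_\infty$ over $\C_p$ carries commuting actions of $GL_d(F)$ and $D^\times$, and admits the following equivariant maps.
\begin{enumerate}
\item A pro-\'etale $GL_d(F)$-torsor $\cM_\infty\rightarrow\PP^{d-1}$, where $D^\times$ acts on $\PP^{d-1}$ through a $d$-dimensional linear representation.
\item A pro-\'etale $D^\times$-torsor $\cM_\infty\rightarrow\Omega$.
\item A map from $\cM_\infty$ to the locally profinite set $F^\times$, on which the two groups act through $\det^{\pm1}$ and $\Nrd^{\pm1}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\cite[Theorem 1.1]{cdn}\label{omega}
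For $1\leq j\leq d-1$, the group $H^j_{\text{\rm\'et}}(\Omega,\F_p)$ is topologically and equivariantly isomorphic to the dual of the $j$-th generalised Steinberg representation of $GL_d(F)$ over $\F_p$. It vanishes for $j\geq d$.
\end{theorem}

All that we use about this representation is that it is a quotient of the space of locally constant functions on $G/Q$ for a proper parabolic subgroup $Q$, and that for $j=1$ its dual is $\F_p[[\cH]]^0$. The isomorphism is given by symbols, so that for $j=1$ the measure $[H']-[H]$ corresponds to the Kummer class of the unit $l_{H'}/l_H$.

\begin{theorem}\label{basic}
Suppose that $D$ has invariant $\pm1/d$ and that $(d-1)[F:\Q_p]\geq2$. Then $H^2(S,\Z/p^h)\cong\Hom(\mu(F),\Z/p^h)$ for all $h\geq1$.
\end{theorem}

\begin{proof}
Inversion identifies $SL_1(D)$ with $SL_1(D^{\rm op})$, so we may take the invariant to be $1/d$. Put $\La=\Z/p^h$. Let $\cM$ be the fibre over $1$ of the third map in Theorem \ref{towers}. Since $\det$ and $\Nrd$ are surjective, $\cM$ is a $G$-torsor over $\PP^{d-1}$ and an $S$-torsor over $\Omega$. So there is an isomorphism of $v$-stacks
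\[
\cX:=[\PP^{d-1}/S]\cong[\cM/(G\times S)]\cong[\Omega/G].
\]

If a locally profinite group $\Gamma$ acts on a rigid space $X$, there is a spectral sequence
\[
E_1^{ij}=H^j(X\times\Gamma^i,\La)\Rightarrow H^{i+j}([X/\Gamma],\La).
\]
The groups on the left may be computed in the \'etale topology. If $X$ is quasicompact and separated, and $Z$ is a profinite set, then $H^j(X\times Z,\La)$ is the group of locally constant maps from $Z$ to $H^j(X,\La)$ \cite[\S14]{scholze}.

We apply this first to $[\PP^{d-1}/S]$, for which $E_2^{ij}=H^i(S,H^j(\PP^{d-1},\La))$. The row $j=1$ is zero. The group $H^2(\PP^{d-1},\La)\cong\La$ is generated by the Chern class of $\mathcal{O}(1)$, and this class extends to $\cX$ because the action of $S$ is linear. Hence
\begin{equation}\label{first}
H^2(\cX,\La)\cong H^2(S,\La)\oplus\La.
\end{equation}

Next we apply it to $[\Omega/G]$, with coefficients in $\F_p$ to begin with. Write $\Omega$ as an increasing union of connected quasicompact open subsets $\Omega_n$. For a profinite set $Z$, the inverse system $H^0(\Omega_n\times Z,\F_p)$ is constant. It follows that $H^1(\Omega\times Z,\F_p)$ is the limit of the groups $H^1(\Omega_n\times Z,\F_p)$, which is the group of continuous maps from $Z$ to $H^1(\Omega,\F_p)$. By Theorem \ref{omega} we obtain
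\[
E_2^{i0}=H^i(G,\F_p),\qquad E_2^{i1}=H^i(G,\F_p[[\cH]]^0),\qquad E_2^{02}\subset H^2(\Omega,\F_p)^G.
\]
Lemma \ref{measures} and Corollary \ref{steinberg} show that $E_2^{01}=E_2^{02}=0$ and that $E_2^{11}$ is one dimensional.

The $G$-equivariant line bundle $\mathcal{O}(1)$ on $\Omega$ has a Chern class $c\in H^2(\cX,\La)$. On $\Omega$ this bundle is trivialised by $l_H$. So the reduction of $c$ modulo $p$ has an image in $E_2^{11}$, represented up to sign by the cocycle that sends $g$ to the Kummer class of $gl_H/l_H$. This is the generator $g\mapsto[gH]-[H]$. In particular the differential $E_2^{11}\rightarrow E_2^{30}$ is zero.

For a finite $\La$-module $\La'$, consider the maps
\[
H^i(G,\La')\oplus H^{i-2}({\rm pt},\La')\rightarrow H^i(\cX,\La')
\]
given by pullback on the first summand and by multiplication by $c$ on the second. They are compatible with long exact sequences in $\La'$. We have just shown that for $\La'=\F_p$ they are bijective when $i\leq2$ and injective when $i=3$. By the five lemma the same is true for every $\La'$. Therefore
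\begin{equation}\label{second}
H^2(\cX,\La)\cong H^2(G,\La)\oplus\La.
\end{equation}
This group is finite by Theorem \ref{split}. We may thus cancel $\La$ from (\ref{first}) and (\ref{second}), and the result follows from Theorem \ref{split}.
\end{proof}

\section{Algebraic cochains}\label{cochains}

If $d\leq4$ then $D$ has invariant $\pm1/d$. From here until the end of Section \ref{descentsec} we therefore assume that $d\geq5$. Let $k$ be an algebraic closure of $\F_q$.

For a perfect $\F_q$-algebra $R$, put $O_R=O_F\otimes_{W(\F_q)}W(R)$. Let $\cS(R)$ be the group of elements of reduced norm one in $O_D\otimes_{O_F}O_R$, and let $\cS_i(R)$ consist of those congruent to $1$ modulo $\Pi^i$. If $m$ is prime to $d$, then $D\otimes F_m$ is a division algebra and $\cS(\F_{q^m})$ is its norm one group. If $d\mid m$, then $\cS(\F_{q^m})$ is an Iwahori subgroup of $SL_d(F_m)$.

Let $T(R)$ be the group of norm one elements of $\F_{q^d}\otimes_{\F_q}R$, embedded in $\cS(R)$ by the Teichm\"uller map $x\mapsto[x]$. Let $V_i(R)$ be $\F_{q^d}\otimes_{\F_q}R$ if $d\nmid i$, and its trace zero subgroup if $d\mid i$. Just as for $R=\F_q$, we have $\cS=T\ltimes\cS_1$ and $\cS_i/\cS_{i+1}\cong V_i$.

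The map $\cS_i\rightarrow V_i$ has a section $s_i$ that is functorial in $R$ and commutes with conjugation by $T$. To define it, choose $\theta\in O_L$ of trace one and put $j=\lfloor i/d\rfloor+1$. The map $y\mapsto\Nrd(1+\theta y)=1+y+\cdots$ is a bijection from $\p^jO_R$ to $1+\p^jO_R$, and $\Nrd(1+[x]\Pi^i)$ lies in $1+\p^jO_R$ for $x\in V_i(R)$. We set
\[
s_i(x)=(1+[x]\Pi^i)(1+\theta y),
\]
where $y\in\p^jO_R$ is the unique element that makes the reduced norm equal to one.

Fix $N\geq2$, and put $U=\cS_1/\cS_N$ and $V=\prod_{i<N}V_i$. The product of the sections $s_i$ is a $T$-equivariant bijection of functors $V\cong U$, which makes $U$ a perfect affine group scheme over $\F_q$. Since the $\cS_i$ form a central series of $\cS_1$, its group law has the shape
\begin{equation}\label{law}
(v\cdot v')_i=v_i+v'_i+c_i(v_1,\ldots,v_{i-1},v'_1,\ldots,v'_{i-1}).
\end{equation}

We now extend scalars to $k$. Let $\phi$ be the $k$-linear automorphism of rings of regular functions given by pullback along the $q$-Frobenius endomorphism. If $d\mid i$, we choose linear coordinates on $V_i$ that are defined over $\F_q$, so that $\phi x=x^q$. If $d\nmid i$, we use the coordinates $x_a(\lambda\otimes r)=\lambda^{q^a}r$ for $a\in\Z/d$, so that $\phi x_a=x_{a-1}^q$. The same formula defines characters $e_a$ of $T$.

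By a \emph{generator} we mean a function $x^{p^s}$, where $x$ is one of these coordinates on $V$ and $s\in\Z$. We call $s$ its \emph{scale}. The generators are permuted by $\phi$, which increases the scale by $f$. Let $E$ be their span, and write $E=E_0\oplus E_1$, where $E_0$ comes from the $V_i$ with $d\mid i$ and $E_1$ from the others. The torus $T$ acts trivially on $E_0$. A generator in $E_1$ of scale $s$ has weight $p^s\alpha$, where $\alpha=e_a-e_b$ is a root of type $A_{d-1}$. We write $\bar E=E/(\phi-1)E$, and define $\bar E_0$ and $\bar E_1$ in the same way. The generators of scale $0\leq s<f$ form a basis of $\bar E$.

\begin{lemma}\label{weights}
The restrictions to $T(\F_q)$ of the characters $p^s\alpha$, where $0\leq s<f$ and $\alpha$ is a root, are non-trivial and pairwise distinct.
\end{lemma}

\begin{proof}
The group $T(\F_q)$ is cyclic of order greater than $q^{d-1}$. For $0\leq a,b<d$, the character $p^s(e_a-e_b)$ raises its elements to the power $p^u-p^v$, where $u=s+fa$ and $v=s+fb$. Suppose that it agrees with a second such character, with exponent $p^{u'}-p^{v'}$.

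At most four indices in $\Z/d$ are involved, and multiplication by $q$ permutes the indices cyclically. Since $d\geq 5$, we may assume that none of them is $d-1$. Then $p^u+p^{v'}$ and $p^{u'}+p^v$ are positive integers, at most $q^{d-1}$, which are congruent modulo $|T(\F_q)|$. So they are equal, and hence $\{u,v'\}=\{u',v\}$ as multisets. As $u\neq v$, we get $u=u'$ and $v=v'$. The same argument proves non-triviality.
\end{proof}

Let $A$ be the cosimplicial algebra of $T$-invariant regular cochains on $U$ with trivial coefficients. Thus $A^\ell=k[U^\ell]^T$, with $T$ acting by simultaneous conjugation. Let $C_m$ be the cosimplicial algebra of $T(\F_{q^m})$-invariant $k$-valued cochains on the finite group $U(\F_{q^m})$, and put $C=C_1$. As $T(\F_{q^m})$ has order prime to $p$, we have
\[
H^i(C_m)=H^i(\cS(\F_{q^m})/\cS_N(\F_{q^m}),k).
\]
Restriction of functions gives maps $A\rightarrow C_m$.

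\begin{lemma}\label{hone}
If $d\mid m$, then $H^1(C_m)=0$. Also $H^1(A)=0$.
\end{lemma}

\begin{proof}
The Iwahori subgroup $\cS(\F_{q^m})$ of $SL_d(F_m)$ is generated by $T(\F_{q^m})$ and its intersections with the root subgroups. These intersections consist of commutators, since every root is non-trivial on $T(\F_{q^m})$. So this group has no non-zero homomorphism to $k$. An element of $H^1(A)$ is a regular $T$-invariant homomorphism from $U$ to the additive group. It vanishes on $U(\F_{q^m})$ whenever $d\mid m$, and so is zero.
\end{proof}

We shall study the map $A\rightarrow C$ by degenerating $U$ to $V$. For a vector space $X$ over $k$, let $P(X)$ be the quotient of its symmetric algebra by the $p$-th powers of the elements of $X$. Note that $P(X\oplus X')=P(X)\otimes P(X')$. Let $X^\bullet$ be the cosimplicial vector space with $X^\ell=X^{\oplus\ell}$ and the structure maps for which $E^\bullet$ is the space of additive cochains on $V$. Define cosimplicial algebras
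\[
B_0=P(E_0^\bullet),\quad \bar B_0=P(\bar E_0^\bullet),\quad B=P(E_1^\bullet)^T,\quad \bar B=P(\bar E_1^\bullet)^{T(\F_q)}.
\]

\begin{lemma}\label{filtration}
There are exhaustive increasing filtrations on $A$ and $C$, indexed by the non-negative integers and compatible with products, the cosimplicial structure, $\phi$ and restriction, such that $\gr A\rightarrow\gr C$ is the natural map
\[
B_0\otimes B\rightarrow\bar B_0\otimes\bar B.
\]
\end{lemma}

\begin{proof}
Give each generator belonging to $V_i$ a positive integer degree $w_i$, to be chosen below. Filter $k[V^\ell]$ by letting the $j$-th step be the span of the products of generators of total degree at most $j$. The $p$-th power of a generator is another generator of the same degree. By the uniqueness of expansions in base $p$, the $j$-th step therefore has as a basis those monomials of degree at most $j$ in which every generator has exponent less than $p$. Hence $\gr k[V^\ell]=P(E^\ell)$. The filtration is preserved by $T$, by $\phi$, and by $p$-th powers and $p$-th roots.

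Choose the $w_i$ inductively, so that $w_i$ exceeds the degree of $x\circ c_i$ for each of the finitely many coordinates $x$ on $V_i$. The same inequality then holds for every generator $x^{p^s}$. By (\ref{law}), the cosimplicial structure maps for $U$ preserve the filtration, and on the associated graded algebra they agree with those for $V$.

Give the ring of functions on $V(\F_q)^\ell$ the quotient filtration. Its $j$-th step is spanned by those of the above monomials that involve only generators of scale $0\leq s<f$. In all there are $|V(\F_q)|^\ell$ such monomials, so they are linearly independent, and the associated graded algebra is $P(\bar E^\ell)$. It remains to take invariants under $T$ and $T(\F_q)$, and both operations are exact.
\end{proof}

\section{Twisted Hochschild complexes}

The ring of functions on the rational points of an affine variety is obtained by dividing by the \emph{ideal} generated by the image of $\phi-1$. We want to divide only by the \emph{subspace} $(\phi-1)A$. The complex introduced in this section measures the difference.

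In this section $A$ may be any cosimplicial commutative $k$-algebra with $A^0=k$, equipped with an automorphism $\phi$. The codegeneracies give an augmentation, so that $A=k\oplus I$ for a cosimplicial ideal $I$. We assume that $\phi-1$ is injective on $I$. This holds for the algebras $A$, $B$ and $B_0\otimes B$ of the previous section, where $\phi$ permutes the non-constant monomials without finite orbits.

For each $\ell$, the spaces $A^\ell\otimes(I^\ell)^{\otimes b}$ with $b\geq0$ form a chain complex under
\begin{align*}
\partial(a_0\otimes\cdots\otimes a_b)={}&\sum_{i=0}^{b-1}(-1)^ia_0\otimes\cdots\otimes a_ia_{i+1}\otimes\cdots\otimes a_b\\
&+(-1)^b\phi(a_b)a_0\otimes a_1\otimes\cdots\otimes a_{b-1}.
\end{align*}
This is the normalised Hochschild complex twisted by $\phi$. It computes $\Tor^{A^\ell\otimes A^\ell}(A^\ell,A^\ell)$, where $a\otimes a'$ acts on the two modules by $aa'$ and $a\phi(a')$ respectively. As $\ell$ varies we obtain a double complex. Let $M(A)$ be its total complex, formed with direct sums, with $A^\ell\otimes(I^\ell)^{\otimes b}$ placed in degree $\ell-b$.

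Using $A=k\oplus I$, let $M_j(A)$ be the subcomplex spanned by the tensors with at most $j$ factors in $I$. Then $M_1(A)$ is the sum of $k$ and the cone of $1-\phi$ on $I$. So projection to $b=0$ gives a quasi-isomorphism
\begin{equation}\label{mone}
M_1(A)\rightarrow A/(\phi-1)A,
\end{equation}
and, writing $H^i=H^i(A)$, there are exact sequences for $i\geq1$
\begin{equation}\label{short}
0\rightarrow H^i/(\phi-1)H^i\rightarrow H^i(M_1(A))\rightarrow\ker(\phi-1\mid H^{i+1})\rightarrow0.
\end{equation}
Define an operator $t$ on $I^{\otimes j}$ by
\[
t(a_1\otimes\cdots\otimes a_j)=(-1)^{j-1}\phi(a_j)\otimes a_1\otimes\cdots\otimes a_{j-1}.
\]
It satisfies $t^j=\phi^{\otimes j}$.

\begin{lemma}\label{bar}
Suppose that $H^1=0$.
\begin{enumerate}
\item The complex $M(A)$ has no cohomology in negative degrees, and
\[
H^0(M(A))=k,\qquad H^1(M(A))\cong\ker(\phi-1\mid H^2).
\]
\item If $H^2$ has no non-zero finite dimensional $\phi$-stable subspace, then $M_1(A)\rightarrow M(A)$ is $2$-connected.
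\item Suppose in addition that the map
\begin{equation}\label{boundary}
\frac{H^2\otimes H^2}{(1-t)(H^2\otimes H^2)}\rightarrow\frac{H^4}{(\phi-1)H^4},\qquad a\otimes b\mapsto ab-a\phi(b)
\end{equation}
is injective. Then $H^3(M_1(A))\rightarrow H^3(M(A))$ is bijective.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop $A$ from the notation. The quotient $M_j/M_{j-1}$ consists of two copies of $I^{\otimes j}$, with $b=j$ and $b=j-1$, and the map $\partial$ between them is $1-t$. So $H^i(M_j/M_{j-1})$ is an extension of the kernel of $1-t$ on $H^{i+j}(I^{\otimes j})$ by its cokernel on $H^{i+j-1}(I^{\otimes j})$.

By the Eilenberg--Zilber theorem $H^*(I^{\otimes j})=H^*(I)^{\otimes j}$, which vanishes below degree $2j$. Hence $M_j/M_{j-1}$ has no cohomology below degree $j$. Thus $M_1\rightarrow M$ is $1$-connected, which proves (1).

Now assume the hypothesis of (2). Let $Y$ be a vector space with an automorphism $\phi$, and let $z\in H^2\otimes Y$ be fixed by $\phi\otimes\phi$. The smallest subspace $X\subset H^2$ with $z\in X\otimes Y$ is finite dimensional and $\phi$-stable, so $z=0$. For $j\geq2$, every K\"unneth summand of $H^{2j}(I^{\otimes j})$ or $H^{2j+1}(I^{\otimes j})$ has $H^2$ as a factor. Since $t^j=\phi^{\otimes j}$, it follows that $1-t$ is injective on both of these spaces. So $M_j/M_{j-1}$ has no cohomology below degree $j+1$, which proves (2).

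The same calculation identifies $H^3(M/M_1)=H^3(M_2/M_1)$ with the source of (\ref{boundary}). By the formula for $\partial(a_0\otimes a_1)$, the connecting map to $H^4(M_1)$ is (\ref{boundary}) followed by the injection in (\ref{short}), up to sign. This proves (3).
\end{proof}

\section{Unramified descent}\label{descentsec}

We return to the algebras of Section \ref{cochains}. The maps $A\rightarrow C$ and $B\rightarrow\bar B$ are multiplicative and $\phi$-invariant. So, taking them to be zero on the terms with $b>0$, they extend to maps of complexes $M(A)\rightarrow C$ and $M(B)\rightarrow\bar B$.

All of these constructions, together with Lemma \ref{filtration}, make sense with $(\phi,\F_q)$ replaced by $(\phi^m,\F_{q^m})$ for any $m\geq1$. We refer to this as working over $\F_{q^m}$.

\begin{proposition}\label{graded}
The map $M(B)\rightarrow\bar B$ is $2$-connected. Over $\F_{q^m}$, for any $m$, the corresponding map is $0$-connected.
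\end{proposition}

\begin{proof}
The cosimplicial algebra $P(E_1^\bullet)$ is the tensor product, over the generators $\xi\in E_1$, of the cochain algebras of the group schemes $\alpha_p={\rm Spec}\,k[\xi]/(\xi^p)$. For $p=2$ its cohomology is therefore the polynomial algebra on classes $\xi$ of degree one. For odd $p$ it is the exterior algebra on these classes, tensored with the polynomial algebra on classes $\beta\xi$ of degree two. The weight of $\beta\xi$ is $p$ times the weight of $\xi$.

The cohomology of $P(\bar E_1^\bullet)$ has the same description in terms of the $\phi$-orbits $\bar\xi$ of generators. The map between the two is the algebra homomorphism with $\xi\mapsto\bar\xi$ and $\beta\xi\mapsto\beta\bar\xi$.

Thus $H^*(B)$ has a basis consisting of the monomials of weight zero, and $H^*(\bar B)$ has a basis consisting of the monomials whose weight is trivial on $T(\F_q)$. In particular $H^1(B)=0$. In positive degrees $\phi$ permutes the monomials up to sign without finite orbits, and we choose the signs so that it permutes the basis. So $H^i(B)$ has no non-zero finite dimensional $\phi^m$-stable subspace for $i>0$. The second assertion now follows from Lemma \ref{bar}(1).

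We list the monomials of weight zero in degrees two and three. In degree two they are the products $a=\xi\eta$ of two generators of opposite weights. We write $s(a)$ for the common scale of $\xi$ and $\eta$. In degree three there are two kinds.
\begin{enumerate}
\item[(i)] Products of three generators of the same scale, whose roots have sum zero. These three roots are distinct.
\item[(ii)] Products $(\beta\xi)\eta$ if $p$ is odd, or $\xi\xi'\eta$ if $p=2$. Here $\xi$ and $\xi'$ have the same weight $\lambda$, and $\eta$ has weight $-p\lambda$.
\end{enumerate}
To see that the list is complete, suppose that three generators have total weight zero and are not all of the same scale. Then the roots of those of least scale have a sum that is divisible by $p$ in the root lattice. A single root is not divisible by $p$. A sum $\alpha+\alpha'$ of two roots is divisible by $p$ only if it is zero, which the third generator rules out, or if $p=2$ and $\alpha=\alpha'$.

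Next we check that (\ref{boundary}) is injective for $B$. Its source has a basis indexed by the orbits of pairs $(a,b)$ of degree two monomials under $t(a,b)=(\phi b,a)$. Put $g(a,b)=s(b)+f-s(a)$. Since $t$ replaces $g$ by $f-g$, we may choose in each orbit a representative with $g\geq f/2$.

Suppose that a non-zero linear combination of these representatives lies in the kernel, and let $(a,b)$ be a pair occurring in it with $g(a,b)$ maximal. As $s(\phi b)-s(a)=g(a,b)>0$, the monomial $a\phi(b)$ is non-zero and determines $a$ and $b$. It cannot lie in the $\phi$-orbit of $\pm a'\phi(b')$ for a different representative $(a',b')$, since $t^2=\phi\times\phi$. So in order to be cancelled, it must lie in the $\phi$-orbit of $\pm a'b'$ for some pair $(a',b')$ that occurs. Comparing scales gives $|g(a',b')-f|=g(a,b)$. Since $f/2\leq g(a',b')\leq g(a,b)$, both values of $g$ are equal to $f/2$. Hence $s(b')<s(a')$, and for some $j$ we have
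\[
(a',b')=(\phi^{j+1}b,\phi^ja)=t^{2j+1}(a,b).
\]
As both pairs are representatives, they are equal. This is impossible because $t$ has no finite orbits, so (\ref{boundary}) is injective.

By Lemma \ref{bar} and (\ref{short}), for $1\leq i\leq3$ the space $H^i(M(B))$ has a basis indexed by the $\phi$-orbits of monomials of weight zero and degree $i$. We compare this with $H^i(\bar B)$. Lemma \ref{weights} says that no generator in $E_1$ has trivial weight on $T(\F_q)$, and that two weights $p^s\alpha$ and $p^{s'}\alpha'$ agree on $T(\F_q)$ only if they lie in the same $\phi$-orbit.

In degree one both spaces are zero. In degree two, no class $\beta\bar\xi$ is invariant under $T(\F_q)$. If $\xi$ and $\eta$ have scales in $[0,f)$, then the weight of $\bar\xi\bar\eta$ is trivial on $T(\F_q)$ exactly when $\xi$ and $\eta$ have opposite weights. So the map is bijective in degree two.

In degree three we must show that distinct orbits are sent to distinct non-zero monomials. An orbit of kind (i) has a unique member of scale in $[0,f)$. Its image is non-zero, determines that member, and involves three distinct characters of $T(\F_q)$. The image of a monomial of kind (ii) is non-zero, and is not of this form, since it has either a factor $\beta\bar\xi$ or a repeated character.

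It remains to recover an orbit of kind (ii) from its image. The scale of $\eta$ is one more than that of $\xi$ and $\xi'$, so it is enough to recognise which factor of the image is $\bar\eta$. For odd $p$ this is clear. For $p=2$ it is possible provided that $\lambda$ and $-2\lambda$ differ on $T(\F_q)$. If they agreed, they would lie in the same $\phi$-orbit. This would force $f=1$ and $e_{a-1}-e_{b-1}=e_b-e_a$, where $e_a-e_b$ is the root underlying $\lambda$, and hence $d=2$. So the map is injective in degree three.
\end{proof}

\begin{proposition}\label{ungraded}
The map $M(A)\rightarrow C$ is $2$-connected. Over $\F_{q^m}$, for any $m$, the corresponding map to $C_m$ is $0$-connected.
\end{proposition}

\begin{proof}
The filtration of Lemma \ref{filtration} induces an exhaustive filtration of $M(A)$ whose associated graded complex is $M(B_0\otimes B)$. So it suffices to prove the same statements for the map $M(B_0\otimes B)\rightarrow\bar B_0\otimes\bar B$. In each graded piece the number $b$ of tensor factors is bounded, so no question of convergence arises in what follows.

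Fix $\ell$ and put $X=E_0^\ell$. The twisted Hochschild complex of $P(X)$ computes $\Tor$ over $P(X\oplus X)$ of the quotients by the ideals generated by
\[
X_1=\{(x,-x)\mid x\in X\}\quad\text{and}\quad X_2=\{(\phi x,-x)\mid x\in X\}.
\]
Since $\phi-1$ is injective on $X$, we can write $X\oplus X=X_1\oplus X_2\oplus X_3$. Then $P(X\oplus X)$ is the tensor product of the algebras $P(X_i)$, and the K\"unneth formula shows that the higher $\Tor$ groups vanish. Thus this Hochschild complex is a resolution of $P(\bar E_0^\ell)=\bar B_0^\ell$.

Applying the Eilenberg--Zilber theorem, first in the variable $b$ and then in the variable $\ell$, we find that the cone of our map is quasi-isomorphic to the tensor product of the complex $\bar B_0$ with the cone of $M(B)\rightarrow\bar B$. As $\bar B_0$ lies in non-negative degrees, the result follows from Proposition \ref{graded}. The same argument applies over $\F_{q^m}$.
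\end{proof}

\begin{corollary}\label{linear}
The restriction map $A/(\phi-1)A\rightarrow C$ is $2$-connected.
\end{corollary}

\begin{proof}
We have $H^1(A)=0$ by Lemma \ref{hone}. In view of (\ref{mone}) and Proposition \ref{ungraded}, it is enough to verify the hypothesis of Lemma \ref{bar}(2).

An automorphism of a finite dimensional vector space over $k$ has finite order. So a finite dimensional $\phi$-stable subspace of $H^2(A)$ is fixed pointwise by $\phi^m$ for some $m$ divisible by $d$. Working over $\F_{q^m}$, Lemma \ref{bar}(1) and Proposition \ref{ungraded} embed the kernel of $\phi^m-1$ on $H^2(A)$ into $H^1(C_m)$, which is zero by Lemma \ref{hone}.
\end{proof}

\begin{theorem}\label{descent}
Let $d\geq5$, let $m$ be prime to $pd$, and put $S'=SL_1(D\otimes F_m)$. For every $h\geq1$, restriction induces an isomorphism from the coinvariants
\[
H^2(S',\Z/p^h)_{\Gal(F_m/F)}\rightarrow H^2(S,\Z/p^h).
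\]
\end{theorem}

\begin{proof}
Let $W_h$ denote Witt vectors of length $h$. The rings $A^\ell$ and $C^\ell$ are perfect, so the $p$-adic filtrations of $W_h(A)$ and $W_h(C)$ have graded pieces isomorphic to $A$ and $C$. Since $\phi-1$ is injective on the augmentation ideal of $A$, the induced filtration of $W_h(A)/(\phi-1)W_h(A)$ has graded pieces $A/(\phi-1)A$. By Corollary \ref{linear}, the lower horizontal map in the commutative square
\[
\begin{array}{ccc}
W_h(A)/(\phi^m-1)W_h(A)&\longrightarrow&W_h(C_m)\\[2pt]
\downarrow&&\downarrow\\[2pt]
W_h(A)/(\phi-1)W_h(A)&\longrightarrow&W_h(C)
\end{array}
\]
is therefore $2$-connected. The upper map is the same map for the division algebra $D\otimes F_m$ over $F_m$, so it is $2$-connected as well.

The upper map is equivariant for $\Gal(F_m/F)$, whose Frobenius generator acts on the source by $\phi$. The left vertical map is the projection to the coinvariants of this action. Taking coinvariants commutes with cohomology, because $m$ is prime to $p$. So the right vertical map identifies $H^2(W_h(C))$ with the coinvariants of $H^2(W_h(C_m))$.

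These two groups are obtained from $H^2(S/S_N,\Z/p^h)$ and $H^2(S'/S'_N,\Z/p^h)$ by the faithfully flat extension of scalars $\Z/p^h\rightarrow W_h(k)$. The theorem follows on passing to the direct limit over $N$.
\end{proof}

\section{Proof of the main theorem}\label{conclusion}

We now prove Theorem \ref{main}, and allow any $d\geq2$ again. By Lemma \ref{perfect} and Proposition \ref{lower}, it suffices to show that
\begin{equation}\label{goal}
H^2(S,\Z/p^h)\cong\Hom(\mu(F),\Z/p^h)
\end{equation}
for all $h\geq1$.

Suppose first that $d=2$ and $F=\Q_p$, so that $p\geq5$ and $w=0$. The group $S_1$ is torsion free, since $\Q_p(\mu_p)$ has degree greater than two. It is therefore a Poincar\'e duality group of dimension three. The group $S$ acts on $H^3(S_1,\F_p)$ through the determinant of the adjoint representation \cite{lazard}, which is trivial. Taking invariants under $S/S_1$, we see that $H^2(S,\F_p)$ is dual to $H^1(S,\F_p)=0$. So both sides of (\ref{goal}) vanish.

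In all other cases $(d-1)[F:\Q_p]\geq2$. If $d\leq4$, then $D$ has invariant $\pm1/d$, and (\ref{goal}) is Theorem \ref{basic}.

Finally let $d\geq5$, and let $r/d$ be the invariant of $D$. By Dirichlet's theorem there is a prime $m>p$ with $rm\equiv1\pmod d$. Then $D\otimes F_m$ has invariant $1/d$, so by Theorem \ref{basic} its norm one group $S'$ satisfies
\[
H^2(S',\Z/p^h)\cong\Hom(\mu(F_m),\Z/p^h).
\]
A group of order $m$ can only act trivially on a finite cyclic $p$-group. Applied to the $p$-primary part of $\mu(F_m)$, this shows that $F_m$ and $F$ have the same $p$-power roots of unity. Applied to $H^2(S',\Z/p^h)$, it shows that this group is equal to its coinvariants under $\Gal(F_m/F)$. Theorem \ref{descent} now gives (\ref{goal}), and the proof is complete. \qed

\section{The dual group of an arbitrary cover}

For $n$ dividing $|\mu(F)|$, the \emph{$n$-fold Brylinski--Deligne cover} of $G$ is the pushout of the metaplectic extension along the power map $\mu(F)\rightarrow\mu_n$.

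\begin{corollary}\label{all}
Let ${\bf G}$ be an absolutely almost simple, simply connected group over $F$, other than the norm one group of the quaternion division algebra over $\Q_2$ or $\Q_3$. Let $\G$ be a topological central extension of $G={\bf G}(F)$ by a finite cyclic group, and let $\epsilon$ be a faithful complex character of that group. Then there are a divisor $n$ of $|\mu(F)|$ and a faithful character $\epsilon'$ of $\mu_n$ such that the category of smooth $\epsilon$-genuine representations of $\G$ is equivalent to the category of smooth $\epsilon'$-genuine representations of the $n$-fold Brylinski--Deligne cover. The equivalence preserves the underlying projective representation of $G$.
\end{corollary}

\begin{proof}
The metaplectic class generates $H^2(G,\Q/\Z)$. This is proved in \cite{pr1,prasad} if ${\bf G}$ is isotropic, and is Theorem \ref{main} otherwise. Identify $\Q/\Z$ with the group of complex roots of unity. The pushout of $\G$ along $\epsilon$ is then isomorphic to the pushout of the metaplectic extension along some character of $\mu(F)$, and this character factors through a faithful character $\epsilon'$ of some $\mu_n$. Both categories consist of the smooth representations of this common pushout on which $\Q/\Z$ acts tautologically.
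\end{proof}

The dual group of \cite{fl,mcn} and the $L$-group of \cite{weissman} are thus available for every such cover. When $G=SL_1(D)$, Theorem \ref{main} shows that there is a unique choice of $(n,\epsilon')$ with $n$ a power of $p$, and the corresponding dual group is $SL_d(\C)/\mu_{d/\gcd(d,n)}$.

We have not treated the quaternion algebras over $\Q_2$ and $\Q_3$. They are exactly the cases in which $\cH$ is one dimensional over $\Q_p$, so that Corollary \ref{steinberg} is unavailable, and $S$ also has $p$-torsion, so that Poincar\'e duality fails. Some exception is necessary. For the algebra over $\Q_3$, Henn's computation of the cohomology of the Morava stabiliser group \cite{henn} shows that $H^2(S,\Z/3)\neq0$, although $w=0$.

\end{document}
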